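# First passage percolation concentrates at the scale of its standard deviation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basu, Sidoravicius and Sly proved stretched exponential concentration at the scale of the standard deviation for rotationally invariant first passage percolation (FPP) in the plane. We prove faster than exponential concentration at that scale, for a rotationally invariant model in every dimension and for a general class of planar models. The main new tool is a variance bound for polytopes. It also shows that the variance of FPP on $\mathbb Z^d$ grows polynomially, in every dimension and direction.

## 1. Results

We consider random metrics $T$ on $\mathbb R^d$, $d\ge2$, with the following properties.

- **(H1)** The law of $T$ is invariant under isometries, and $b^{-1}|x-y|\le T(x,y)\le b|x-y|$.
- **(H2)** Any two points are joined by a *geodesic*: a finite sequence with steps of length at most 1 along which $T$ is additive.
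- **(H3)** $T$ is a function of a Poisson process or a white noise, and $T(x,y)$ is determined by the noise within distance $b(1+|x-y|)$ of $x$.
- **(H4)** Increasing functions of $T$ are positively correlated.

Write $T_n=T(0,ne_1)$, $\sigma_n^2=\operatorname{Var}T_n$ and $\mu=\lim \mathbb ET_n/n$.

The Riemannian FPP of [1,2] is one example. Another is the **shortcut metric**. Take a homogeneous isotropic Poisson process of unit segments, called shortcuts, with independent costs uniform on $[\frac12,1]$. A path consists of whole shortcuts and of straight walks, which cost their length. Then $T(x,y)$ is the least cost of a path from $x$ to $y$. Optimal paths between fixed points or endpoints of shortcuts are a.s. unique, since the costs are continuous.

**Previous results.** The main theorem of Basu, Sidoravicius and Sly [1] is
$$\mathbb P(|T_n-\mathbb ET_n|>t\sigma_n)\le2e^{-ct^\theta},\qquad \theta\le10^{-4}.$$
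It concerns planar models, under hypotheses that include $\sigma_n^2\ge n^{1/6}$. The authors remark that their argument does not appear to extend to $d\ge3$, even if polynomial growth of $\sigma_n$ is assumed.

They later obtained $\sigma_n^2\le n^{1-\varepsilon}$ in the plane [2]. Armstrong and Bou-Rabee [3] proved exponential concentration at scale $n^{(1-\varepsilon)/2}$ in all dimensions. That scale is only an upper bound for $\sigma_n$. They also report gaps in [1,2]. We use no theorem from these three papers.

On $\mathbb Z^2$, the best general lower bound for the variance is of order $\log n$, with polynomial bounds in directions of curvature [4,5,6]. For $d\ge3$, to my knowledge, the variance was not known to diverge; see [7].

**Theorem 1.** Let $T$ be either

1. the shortcut metric, in any dimension $d\ge2$; or
2. any planar metric satisfying (H1)–(H4) and $\limsup \log\sigma_n/\log n>0$.

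There is $\alpha=\alpha(d)>0$, and there are constants $c,C,n_0$, such that for all $n\ge n_0$ and $t\ge0$,
$$\mathbb P(|T_n-\mathbb ET_n|>t\sigma_n)\le 2\exp\big(-ct^{1/(1-\alpha)}\big).$$
Moreover:

- $0\le\mathbb ET_n-\mu n\le C\sigma_n$;
- $\sigma_n\ge c(n/m)^\alpha\sigma_m$ for $1\le m\le n$;
- a geodesic from $0$ to $ne_1$ moves further than $t\sqrt{n\sigma_n}$ from the axis with probability at most $2e^{-ct^2}$.

For $d=2$, every $\alpha<1/5$ is allowed.

**Theorem 2.** For each $d\ge2$ there is $a>0$ with the following property. Give the edges of $\mathbb Z^d$ i.i.d. nonnegative weights with finite variance and a lower semicontinuous density, for example exponential or uniform. Then $\operatorname{Var}T(0,x)\ge|x|^{a}$ for all large $|x|$.

Thus the planar tail exponent rises from $10^{-4}$ to any number below $5/4$, and the theorem holds in every dimension, with no variance hypothesis in case 1. Theorem 1 does not cover every model in the axiomatic class of [1], nor Riemannian FPP in $d\ge3$. For the latter, Corollary 7 and Lemma 9 give the same tails at the scale $\max_{m\le n}(n/m)^\alpha(1+\sigma_m)$.

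**Method and credit.** Given a geodesic and the weights off it, the weights on it are uniform on a polytope. Cutting the geodesic at one edge enlarges this polytope only polynomially, because there are only polynomially many edges. This forces a large variance (§§2–3). In §6 we apply the same principle at large scales.

Record scales and the strategy of Lemmas 5, 6 and 8 come from [1]. The planar argument in §5 is a block version of [4], as in [1]. The bootstrapping of tail exponents is in the spirit of [8]. The chains of §2 are a continuous form of those in [9]. Section 6 uses resampling as in [10], and the familiar idea that disjoint atypically fast paths are ruled out by the BK inequality.

We use the Efron–Stein and Harris inequalities, and two further tools:

- **Prékopa's theorem [11].** If $X$ has a log-concave density and the $f_i$ are concave, then $\mathbb P(f_i(X)\ge s_i\ \forall i)$ is log-concave in $(s_i)$.
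- **The BK inequality [12].** Increasing events $A,B$ of a marked Poisson process in a bounded region occur on disjoint sets of points with probability at most $\mathbb P(A)\mathbb P(B)$.

## 2. Interval polytopes

Write $w(I)=\sum_{i\in I}w_i$. An *interval polytope* is a set
$$P=\{w\in[0,\infty)^N:\ w(I)\le b_I\text{ for all intervals }I\},\qquad 0<b_I<\infty .$$
Lowering coordinates never leaves $P$. Put
$$P^\tau=\{w:\ w1_{[1,\tau]}\in P\text{ and }w1_{[\tau,N]}\in P\}.$$

**Proposition 3.** For each $D$ there is $a=a(D)>0$ such that the following holds for every $\beta\in(0,1)$ and $n\ge n_0(D,\beta)$. Let $w$ be uniform on an interval polytope with $|P^\tau|\le n^D|P|$ for all $\tau$. Suppose $\mathbb P(w_i\ge1)\ge\beta$ for at least $n$ indices $i$. Then $\operatorname{Var}\sum_iw_i\ge n^a$.

**Proof.** Mark $n$ such indices and relabel them $1,\dots,n$. We never move the other coordinates. Given them, the marked coordinates obey interval constraints $w(I)\le b_I$, and $b_I-w(I)$ is the *slack* of $I$. By Prékopa's theorem $\mathbb P(w_i\ge t)\ge\beta^t$ for $t\le1$, so
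$$\mathbb P(w_i<t)\le t\log(1/\beta).\tag{1}$$

Fix a large integer $M=M(D)$ such that $\varepsilon=M^{-1/2}\le\frac14$ satisfies
$$(1+\varepsilon)^{M/2}\ge12\cdot16^{20D},\qquad(1-2\varepsilon^2-\varepsilon^3)^M\ge e^{-3}.$$
Suppose the variance is below $n^a$. Call a quantity *small* if its limsup as $n\to\infty$ is bounded by a function of $(a,D)$ that tends to 0 with $a$. Constants $C$ depend only on $D$.

A *block* of level $h$ is any interval of length $4^h$ in $[1,n]$, where $0\le h\le H=\lfloor\log_{16}n\rfloor$. Its *children* are its second and third quarters. Let $B^+$ be the set of integers within distance $6M|B|$ of $B$. We write $\operatorname{Av}$ for the average over a uniform level and a uniform block of that level.

**Step 1: chains.** Let $P_B$ be the polytope in the coordinates of $B$ defined by the constraints $I\subset B$. We construct piecewise linear, volume preserving coordinates $(\text{label},x_B)$ on $P_B$, with $0\le x_B\le u_B(\text{label})$. For a fixed label, the coordinates of $w$ are continuous nondecreasing functions of $x_B$, and $w(B)-x_B$ is constant. Such a curve is a *chain*.

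At level 0 take $x_B=w_i$. At higher levels, order the two children by a fair coin attached to $B$. Fix their labels and the coordinates in the outer quarters. On $[0,u_1]\times[0,u_2]$ put
$$y=\min(x_2,u_1-x_1),\qquad x_B=x_1+x_2-y=x_1+(x_1+x_2-u_1)^+.\tag{2}$$
This change of variables preserves area. A level set of $y$ runs from $(0,y)$ to $(u_1-y,y)$ and then to $(u_1-y,u_2)$, with arclength $x_B$. Add $y$ to the label and cut the chain where it leaves $P_B$.

Only the middle half of $B$ moves along a chain. So a constraint that involves moving coordinates and is not contained in $B$ has length at least $|B|/4$.

Let $x_B^*\le u_B$ be the largest value of $x_B$ that keeps $w$ in $P$ when everything else is fixed. Given everything else, $x_B$ is uniform on $[0,x_B^*]$. Hence $\mathbb E(x_B^*)^2\le12n^a$. By (2), $x_B\ge w_i$ for an index $i$ chosen by the coins. With (1), uniformly in $B$,
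$$\mathbb P(x_B^*\notin[n^{-a},n^a])\to0,\qquad -C_\beta\le\mathbb E\log x_B\le a\log n+C.\tag{3}$$

Let $p_B\ge0$ be the average of $\log(x_B/x_1)$ over the two orders of the children. Then $\mathbb E\log x_B$ equals $\mathbb Ep_B$ plus the mean of the corresponding expectations for the children. Average over translates, with boundary error $O(n^{-1/2}\log n)$, and sum over levels. By (3), $\operatorname{Av}\mathbb Ep_B$ is small.

**Step 2: rough blocks are rare.** Call $B$ *$\delta$-rough* if some interval of length at least $|B|/4$ meeting $B^+$ has slack below $\delta$, but no interval containing $B^+$ does.

Let $\rho(t)$ be the maximum of $\operatorname{dist}(t,\mathbb Z\setminus I)$ over intervals $I$ of slack below $\delta$. If $B$ is $\delta$-rough, at least $|B|/12$ points $t$ within distance $C|B|$ of $B$ satisfy $|B|/12\le\rho(t)\le C|B|$. A given $t$ occurs in this way at no more than $C$ levels, and for no more than $C|B|$ blocks per level. So there are at most $Cn$ $\delta$-rough blocks in all levels together.

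Call $B$ *rough* if it is $\delta$-rough for some power of two $\delta\in[n^{-2a},n^a]$. There are $O(1+a\log n)$ such $\delta$, so $\operatorname{Av}\mathbb P(B\text{ rough})$ is small.

**Step 3: what stops a chain.** Let $\mathcal E_B$ be the union of two events:

- (a) $x_B^*=u_B$;
- (b) $x_B^*<u_B$, and after raising $x_B$ to $x_B^*$, every interval containing $B^+$ has slack at least $x_B^*/(2M)$.

We claim that $\operatorname{Av}\mathbb P(\mathcal E_B)$ is small.

Event (b) does not involve $x_B$. Given it, $x_B^*-x_B<x_B^*/(4M)$ with probability $1/(4M)$. The constraint that stops the chain then has slack below $x^*_B/(4M)$. So $B$ is rough, apart from the exceptional event in (3).

For (a), let $B_1,B_2$ be the children of $B$ in either order, and fix $\eta>0$. Discard the events that $B_1$ is rough, that $x_1^*\notin[n^{-a},n^a]$, that $x_1/x_1^*\notin[\eta,1-\eta]$, and that $x_2<\eta x_2^*$.

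Suppose $x_1^*=u_1$. Intervals containing $B_1^+$ have slack at least $\eta u_1$. Since $B_1$ is not rough, intervals of length at least $|B_2|/4$ meeting $B_2$ have slack at least $\eta u_1/2$. Thus $x_2^*\ge\min(u_2,\eta u_1/2)$.

If $u_2\le\eta u_1/2$, then $u_2\le x_1/2$. Formula (2) in the reversed order gives $p_B\ge\frac12\log2$.

Otherwise $x_2\ge\eta^2u_1/2$. The event $\{x_1^*=u_1,\ x_2\ge\eta^2u_1/2\}$ does not involve $x_1$. Given it, $u_1-x_1\le\eta^2u_1/4$ with probability $\eta^2/4$, and then $p_B\ge\frac12\log(1+\eta^2/4)$. Altogether,
$$\mathbb P(x_1^*=u_1)\le3\eta+\mathbb P(B_1\text{ rough})+C\eta^{-4}\mathbb Ep_B+o(1).$$
Since $\eta$ is arbitrary, the claim follows.

When $x_B^*<u_B$, let $I_B(w)$ be the first interval, in a fixed order, whose constraint fails for all $x_B>x_B^*$.

**Step 4: exchanges.** Put $\Lambda=4^{10}$ and $K=\lfloor H/10\rfloor$. Independently choose uniform integers $\tau\in[n/3,2n/3]$ and $d_j\in[M\Lambda^j,2M\Lambda^j]$ for $1\le j\le K$. At *scale* $j$ take two groups of $M$ consecutive blocks of length $\Lambda^j$. One group ends at $\tau-d_j$ and the other starts at $\tau+d_j$. All these blocks are disjoint.

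The *exchange* at scale $j$ acts on their chain coordinates. In the group with the smaller $\sum x_B$, it multiplies each $x_B$ by $1+\varepsilon$. In the other group, whose sum we call $X$, it multiplies each $x_B$ by $1-\varepsilon-\varepsilon^2$. The total weight drops by at least $X/M$, and the Jacobian is at least $e^{-3}$.

For $U\subset\{1,\dots,K\}$, let $w^U$ be the result of the exchanges at the scales in $U$. Call $U$ *bad* if $w^U$ is undefined or lies outside $P$.

Let $U$ be a minimal bad set, with least element $i$ and greatest element $j$. Start from $w^{U\setminus\{j\}}\in P$. Lower the larger group at scale $j$, then raise the blocks of the smaller group one at a time. Let $w'\in P$ be the configuration just before the first raise that fails, and let $B$ be the block concerned.

In $w'$ we have $x_B^*\le2X$. Intervals containing $B^+$ contain both groups, so they keep slack at least $X/M$. Hence $w'\in\mathcal E_B$.

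If $i<j$, then $\{j\}$ is not bad, so $x_B^*<u_B$. The constraint $I_B(w')$ fails for $w^U$ but holds for $w^{U\setminus\{i\}}$. The exchange at scale $i$ therefore increases its sum. So $I_B(w')$ has an endpoint within $3M\Lambda^i$ of $\tau$.

Fix the groups, the coins, $B$, and which side is smaller at each scale of $U$. Then $w\mapsto w'$ is injective, with Jacobian at least $2^{-M}e^{-3|U|}$. Neither $\mathcal E_B$ nor $I_B$ depends on $\tau$. A given block $B$ of length $\Lambda^j$ satisfies
$$\mathbb P(B\text{ is used})\le C/n,\qquad \mathbb P(B\text{ is used},\ \tau=t)\le C/(n\Lambda^j).$$
Let $e_j$ be the average of $\mathbb P(\mathcal E_B)$ at level $10j$. Changing variables and then averaging over the groups gives
$$\mathbb P(U\text{ is minimal bad})\le C(2e^3)^{|U|}\min(e_j,\Lambda^{i-j}).$$
So the expected number of scales that lie in some minimal bad set is at most
$$C\sum_j\sqrt{e_j}\sum_{s\ge0}(s+1)(4e^3)^s\Lambda^{-s/2}\le C\sum_j\sqrt{e_j}.$$
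By Step 3 this is $K$ times a small quantity. Fix $a$ small enough. Then, with probability at least $\frac12$, the set $\mathcal K$ of remaining scales has at least $K/2$ elements. No subset of $\mathcal K$ is bad.

**Step 5: too much volume.** Split $\mathcal K=\mathcal K_L\cup\mathcal K_R$ according to the side of the smaller group. Define $\Phi(w)$ by raising the smaller group at every scale in $\mathcal K$ and lowering nothing.

Up to $\tau$, $\Phi(w)$ agrees with $w^{\mathcal K_L}\in P$. From $\tau$ on, it agrees with $w^{\mathcal K_R}\in P$. So $\Phi(w)\in P^\tau$. For each of the at most $3^K$ values of $(\mathcal K_L,\mathcal K_R)$, the map $\Phi$ is injective with Jacobian $(1+\varepsilon)^{M|\mathcal K|}$. Since $n\le16^{20K}$,
$$\mathbb P(|\mathcal K|\ge K/2)\le3^K(1+\varepsilon)^{-MK/2}n^D\le4^{-K}.$$
This contradicts Step 4. ∎

## 3. Polynomial growth of the variance

Suppose that, conditionally on some auxiliary randomness, we have:

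- a finite set $V$, independent random elements $\xi_v$, and numbers $x_v=x_v(\xi_v)$ uniform on $[0,u_v]$;
- countably many *routes* $\gamma$, each carrying an ordered list of $|\gamma|$ distinct elements of $V$, with corresponding vector $x_\gamma$;
- a route $\Gamma$ and a number $X$, both functions of $\xi$.

**Lemma 4.** Assume the following.

- **(R1)** Given $(\xi_v)_{v\notin\gamma}$, the event $\Gamma=\gamma$ is either null or a.s. equal to $\{x_\gamma\in P_\gamma\}$, for an interval polytope $P_\gamma\subset\prod[0,u_v]$. On this event $X-\sum_{v\in\gamma}x_v$ is constant.
- **(R2)** Almost surely, for each $v$, at most two pairs $(\gamma,\tau)$ with $\gamma$ non-null have $v$ in position $\tau$ and $x_\gamma\in P_\gamma^\tau$.
- **(R3)** Unconditionally, $\mathbb E|V|\le n^D$ and $\mathbb E\big[\#\{v\in\Gamma:x_v\ge\delta\}/\max(n,|\Gamma|)\big]\ge\beta$.

Then $\operatorname{Var}X\ge c\,\delta^2n^{a(D+1)}$ for $n\ge n_0$, where $c$ and $n_0$ depend only on $D$ and $\beta$.

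**Proof.** Let $\mathcal F$ be generated by the auxiliary randomness, $\Gamma$, and the $\xi_v$ off $\Gamma$. Given $\mathcal F$, the vector $x_\Gamma$ is uniform on $P_\Gamma$. Also
$$\mathbb E\sum_\tau\frac{|P_\Gamma^\tau|}{|P_\Gamma|}=\mathbb E\,\#\{(\gamma,\tau):x_\gamma\in P_\gamma^\tau\}\le2n^D.$$
With probability at least $\beta/2$, the conditional expectation of the ratio in (R3) is at least $\beta/2$. Then at least $\beta n/4$ indices satisfy $\mathbb P(x_v\ge\delta\mid\mathcal F)\ge\beta/4$. With probability at least $\beta/4$, all the volume ratios are in addition at most $8n^D/\beta\le(\beta n/4)^{D+1}$. Apply Proposition 3 to $x_\Gamma/\delta$. ∎

Conditions (R1) and (R2) hold in any graph with a.s. unique geodesics in which the edges $v\in V$ have weights $l_v+x_v$ and all other weights are fixed. The routes are the self-avoiding paths between two given vertices, and $\Gamma$ is the geodesic.

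Indeed, $\gamma$ is a geodesic exactly when each of its subpaths costs no more than the distance between its ends after the random edges of $\gamma$ are deleted. These are interval constraints, which gives (R1).

For (R2), let $x_\gamma\in P_\gamma^\tau$. The part of $\gamma$ up to and including its $\tau$-th random edge is a geodesic when the later $x_v$ are set to zero. It remains one when they are raised. The same holds for the part starting with that edge. So the edge and its orientation determine $\gamma$.

**Proof of Theorem 2.** Let $f$ be the density. Sample $(t_e,y_e)$ uniformly under its graph, and condition on the component $(l_e,l_e+u_e)$ of the open set $\{f>y_e\}$ that contains $t_e$. Then $x_e=t_e-l_e$ is uniform.

Choose $\delta$ with $\mathbb P(x_e<\delta)\le(8d)^{-2}$. The probability that some $j$-step self-avoiding path from 0 has at least $j/2$ edges with $x_e<\delta$ is at most $2^{-j}$. Let $n=\|x\|_\infty$, so that $\mathbb ET(0,x)\le Cn$. With probability tending to 1, the geodesic has between $n$ and $n^2$ edges, and half of them have $x_e\ge\delta$. Apply Lemma 4 with $V$ the set of edges in $[-n^2,n^2]^d$. ∎

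For the shortcut metric we similarly get, with $a_0=a(d+2)$,
$$\sigma_n^2\ge cn^{a_0}\quad\text{for large }n.\tag{4}$$
To see this, condition on the positions, let $V$ be the shortcuts within distance $2n$ of 0, and let $x_v$ be the cost minus $\frac12$. Since $\mathbb ET_1<1$, we have $\mathbb E|\Gamma|\ge2(n-\mathbb ET_n)\ge2c_1n$. The geodesic has length at most $2n$, so $|\Gamma|\le2n$.

Put $j=\lceil c_1n\rceil$. Consider sequences of $j$ distinct shortcuts with $x_v<\delta$ that a curve of length $2n$ from 0 can visit. Their expected number is at most $(C\delta)^j(2n)^{dj}/(dj)!\le(C'\delta)^j$. So (R3) holds for small $\delta$, with $D=d+1$.

## 4. Estimates at a regularised scale

Assume (H1)–(H4) and divide $T$ by $\mu$, so that $\mathbb ET_n\ge n$. Write $z=(z_1,z_\perp)$ and put
$$F(x,y)=T(x,y)-|x-y|,\qquad\kappa(x,y)=|x-y|-(y_1-x_1),\qquad S=F+\kappa,$$
and $F_n=T_n-n$. The *reduced cost* $S$ is additive along geodesics. If $z$ lies on a geodesic from $x$ to $y$, then
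$$|x-z|+|z-y|-|x-y|=F(x,y)-F(x,z)-F(z,y).\tag{5}$$
Applied at a first exit, (5) confines geodesics near segments wherever $|F|$ is small.

Fix $\alpha\in(0,\frac14)$. Constants may now depend on $\alpha$ and the model. Define
$$\|X\|=\inf\{q:\mathbb Ee^{(|X|/q)^{1+\alpha}}\le2\},\qquad Q_n=\max_{1\le m\le n}(n/m)^\alpha(1+\|F_m\|).$$
Call $m$ a *record* if $Q_m=1+\|F_m\|$. If $m$ is the largest record not exceeding $n$, then $Q_n=(n/m)^\alpha Q_m$. We have $\sigma_n\le CQ_n$ and $Q_n\ge n^\alpha$. By (H1) and the subadditive ergodic theorem, $Q_n=o(n)$.

**Lemma 5.** Let $\mathcal C$ be a cylinder of length $n\ge1$ and radius $\rho\le n$, and let $q\ge Q_{30n}$. Then
$$\Big\|\sup_{x,y\in\mathcal C}|F(x,y)|\Big\|\le Cq\log\big(2+\rho/\sqrt{nq}\big).$$

**Proof.** For $\ell_j=2^{-j}n\ge1$ put $q_j=2^{-\alpha j}q$ and $w_j=\min(\ell_j/10,\sqrt{\ell_jq_j})$. Choose $\mathcal N_j\subset3\mathcal C$ so that every segment of length $\ell_j$ in $3\mathcal C$ passes within $w_j$ of $\mathcal N_j$. If $\ell_j\ge12\rho$, use $w_j$-nets of cross-sections spaced $\ell_j/2$ apart. Otherwise use a $w_j$-net of $3\mathcal C$. In both cases $|\mathcal N_j|\le(2^j(2+\rho/\sqrt{nq}))^C$.

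Let $X_j$ be the maximum of $|F|$ over pairs in $\mathcal N_j\cup\mathcal N_{j+1}$ at distance at most $30\ell_j$. Each such pair has $\|F\|\le Cq_j$. So $X=\sum_j(X_j+q_j)$ obeys the asserted bound.

Take $x,y\in3\mathcal C$ with $10\ell_i<|x-y|\le20\ell_i$; bounded distances are trivial. For each $j\ge i$, choose a point of $\mathcal N_j$ near the part of $[x,y]$ at distance $[2\ell_j,3\ell_j]$ from $x$. Do the same from $y$. The polygon through these points has length at most $|x-y|+C\sum q_j$. Hence $F(x,y)\le CX$.

If $x,y\in\mathcal C$, extend the segment at both ends by between $2\ell_i$ and $3\ell_i$, to within $w_i$ of points $x',y'\in\mathcal N_i$. Then
$$F(x,y)\ge F(x',y')-F(x',x)-F(y,y')-Cq_i\ge-CX.\qquad∎$$

**Lemma 6.** There are $C_*,C,c$ such that the following holds for $n\ge1$ and integers $k\ge1$. Put $q=Q_{C_*n}$, $W=\sqrt{nq}$ and
$$Y=\sup\sum_i\Big(c\,\frac{|z^{i+1}_\perp-z^i_\perp|}W-\frac{S(z^i,z^{i+1})}q\Big).$$
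The supremum is over sequences indexed by a subinterval of $\{0,\dots,k\}$ that start within $W$ of the axis and satisfy $|z^i_1-in|\le n$. Then $\mathbb Ee^Y\le C^k$ and $\mathbb Ee^{|F_{kn}|/q}\le C^k$.

**Proof.** Divide $\mathbb R^{d-1}$ into cells of side $W$, indexed by $v\in\mathbb Z^{d-1}$. Let $Y_{i,v}$ be the supremum of $(2cs-S(z,z')/q)^+$ over single steps from index $i$ with $z_\perp$ in cell $v$, where $s=|z_\perp-z'_\perp|/W$.

For a large constant $C_1$ and small $c$, (H1) shows that steps longer than $C_1n$ contribute zero. Shorter steps have $\kappa\ge c's^2q$. Lemma 5, applied to dyadic ranges of $s$, gives $\mathbb Ee^{\lambda Y_{i,v}}\le C(\lambda)$ for every $\lambda$.

By (H3), these variables are independent for indices $i$ at least $K_0$ apart, where $K_0$ is a constant. Hölder's inequality gives $\mathbb E\prod_ie^{Y_{i,v_i}}\le C^k$ for each sequence of cells. Sum over sequences with weights $\prod_iCe^{-c|v_{i+1}-v_i|}$ to get $\mathbb Ee^Y\le C^k$.

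Cutting a geodesic where it first passes the hyperplanes $z_1=in$ shows that $-F_{kn}/q\le Y$. For the other sign, use $F_{kn}\le\sum_iF((i-1)ne_1,ine_1)$ and Hölder's inequality. ∎

**Corollary 7.** For $n\ge2$ we have $Q_n\le CQ_{n/2}$, and
$$\mathbb P(|F_n|>tQ_{n/2})\le C\exp(-ct^{1/(1-\alpha)}),\tag{6}$$
$$\mathbb P\big(\text{a geodesic from }0\text{ to }ne_1\text{ reaches }|z_\perp|>t\sqrt{nQ_n}\big)\le2e^{-ct^2}.\tag{7}$$
Along no sequence of records $m\to\infty$ does $F_m/Q_m$ tend to 0 in probability.

**Proof.** For $2C_*\le k\le n$, Lemma 6 at length $n/k$ gives $\mathbb P(|F_n|>Ck^{1-\alpha}Q_{n/2})\le e^{-k}$. For $k>n$ this is trivial, so (6) follows. Since $1/(1-\alpha)>1+\alpha$, it gives $Q_n\le CQ_{n/2}$.

It also makes the variables $\exp((2|F_m|/Q_m)^{1+\alpha})$ uniformly integrable. Their means are at least 2 at large records, which proves the last claim. The event in (7) forces $\sup|F|\ge ct^2Q_n$ in a cylinder of length $Cn$ and radius $t\sqrt{nQ_n}+1$, by (5). Now use Lemma 5. ∎

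**Lemma 8.** For every large record $m$ there is $\ell\in[cm,m]$ with $\mathbb P(F_\ell\le-cQ_m)\ge c$.

**Proof.** Put $q=Q_m$ and $W=\sqrt{mq}$. If the lemma fails, then along some records $m\to\infty$,
$$\sup_{\varepsilon m\le\ell\le m}\mathbb P(F_\ell\le-\varepsilon q)\to0\quad\text{for every }\varepsilon>0 .$$
A *window* is a cylinder about the axis of length $O(m)$ and radius $O(W)$.

*In every window, $\inf F\ge-o(q)$ in probability.* By Lemma 5, the supremum of $|F|$ over pairs in the window with horizontal separation at most $2\varepsilon m$ has norm $O(\varepsilon^{\alpha/2}q)$. A pair with separation in $[\varepsilon m,m/2]$ can be extended at both ends by between $\varepsilon m/2$ and $\varepsilon m$, to points of a grid of mesh $\frac12\varepsilon m\times\varepsilon W$, with length error $O(\varepsilon q)$. As in Lemma 5, this reduces the claim to boundedly many pairs, where the assumption applies. For longer pairs, cut the geodesic into boundedly many pieces. By (5) and Lemma 5, it stays in a large enough window with probability close to 1.

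*Blocked tubes.* By Corollary 7 we may assume $\mathbb P(F_m\ge2c_1q)\ge2c_1$. Use the inequality $S(x,y)\ge F_m-S(0,x)-S(y,me_1)$, and choose $\varepsilon$ and then $\delta$ small. With probability at least $c_1$, we have $S(x,y)\ge c_1q$ whenever $x,y$ lie within $2\delta W$ of the axis and within 1 of the hyperplanes $z_1=\varepsilon m$ and $z_1=(1-\varepsilon)m$ respectively. Call this a blocked tube.

Cover the cell $[0,W)^{d-1}$ by boundedly many balls of radius $\delta W$. By (H3), with probability $1-\varepsilon_k$, where $\varepsilon_k\to0$, each line in direction $e_1$ through their centres carries a blocked tube in $0\le z_1\le km$. A geodesic that starts in this cell and crosses this slab must traverse a blocked tube or move sideways by $\delta W$. The latter gives $\kappa\ge c\delta^2q/k$.

*Contradiction.* Let $q\,\xi(v)$ be the infimum of $S$ from $[0,1]\times\text{cell }0$ to $[km,km+1]\times\text{cell }v$. When $|v|W>C_1km$, replace $\xi(v)$ by its deterministic lower bound $c|v|$.

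We have shown that, for some $\eta=\eta(k)>0$ and each fixed $v$, the inequality $\xi(v)\ge\eta(1+|v|)$ fails with probability at most $\varepsilon_k1_{\|v\|_\infty\le1}+o(1)$. The exponential moments in the proof of Lemma 6 justify dominated convergence. So for fixed $\lambda$,
$$\limsup_m\sum_v(\mathbb Ee^{-\lambda\xi(v)})^{1/K_0}\le3^d\varepsilon_k^{1/K_0}+\sum_ve^{-\lambda\eta(1+|v|)/K_0}.$$
Choose $k$, then $\lambda$, then $m$, so that the sum is below $\frac12$. Summing over sequences of cells as in Lemma 6 gives $\mathbb E\exp(-\lambda F_{jkm}/(K_0q))\le2^{-j}$ for all $j$. By Jensen's inequality $\mathbb EF_{jkm}$ grows linearly in $j$. This contradicts $\mathbb EF_n=o(n)$. ∎

**Lemma 9.** We have $Q_n\le C\max_{1\le\ell\le n}(n/\ell)^\alpha(1+\sigma_\ell)$. For $k\ge2$ and $n\ge n_0(k)$, also $Q_{kn}\le Ck^{3/4}Q_n$.

**Proof.** Since $\mathbb EF_\ell\ge0$, Lemma 8 gives $\sigma_\ell\ge cQ_m$ for some $\ell\le m$ at each large record $m$. This proves the first claim. For the second, it suffices to show $\sigma_\ell\le C\sqrt k\,Q_n\log k$ for $n\le\ell\le kn$.

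By (H3), $T_\ell$ depends on $Ck$ slabs of width $n$. Resample one of them to get $T'$. Let $x,y$ be the first and last points of the old geodesic within $2b+1$ of that slab. Then $T'_\ell-T_\ell\le|F(x,y)|+|F'(x,y)|$.

By Corollary 7, outside probability $2e^{-ck^2}$ these points lie within $k^C\sqrt{nQ_n}$ of the axis. Use Lemma 5 there, and Cauchy–Schwarz on the exceptional event. This gives $\mathbb E((T'_\ell-T_\ell)^+)^2\le C(Q_n\log k)^2$. The Efron–Stein inequality finishes the proof. ∎

Iterating with one large $k$ gives $Q_N\le C(N/m)Q_m$ for all $N\ge m\ge1$.

## 5. Geometry above a record, and the planar case

Assume that the records are unbounded. Let $m$ be a record and $k$ a large integer, and put $\ell=km$ and $E=kQ_m$. We use the coordinates
$$t(z)=z_1/\ell,\qquad y(z)=z_\perp/\sqrt{\ell E},$$
and measure costs, $F$, $S$ and $\kappa$ in units of $E$. In §§5–6, "whp" and $o(1)$ refer to $m\to\infty$ followed by $k\to\infty$. Euclidean errors of size $O(1)$ cost $o(1)$, so we regard a point within Euclidean distance 1 of a surface as lying on it.

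In any fixed bounded region, a step with increments $(\Delta t,\Delta y)$ satisfies
$$\kappa\ge\frac{|\Delta y|^2}{2(\Delta t)^++o(1)},\qquad\kappa\le\frac{|\Delta y|^2}{2\Delta t}\ \text{ if }\Delta t>0,\qquad\kappa\ge\frac\ell E\to\infty\ \text{ if }\Delta t\le-1.\tag{8}$$
The *gain* of a path is its horizontal displacement minus its cost, that is, $-S$. The following facts hold in any fixed bounded region, for any fixed $\lambda\in(0,1]$, once $k$ and then $m$ are large. The constants do not depend on the region or on $\lambda$.

- **(A)** Whp $\sup|F|\le\rho:=k^{-1/8}$.
- **(B)** With probability at least $e^{-C'\lambda k}$, the cylinder $\{0\le t\le\lambda,|y|\le1\}$ contains a path of gain at least $2g\lambda$ between two prescribed points of the axis. Here $g\in(0,1]$.
- **(C)** Outside probability $e^{-2C'\lambda k}$, all pairs in $\{0\le t\le\lambda\}$ satisfy $S\ge c_0|\Delta y|-C_0\lambda$. Here $C_0\ge1$.
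- **(D)** Outside probability $e^{-ck}$, all pairs in $\{0\le t\le1\}$ satisfy $S>-g$.

Fact (A) follows from Lemmas 5 and 9. For (B), Lemmas 8 and 5 and (5) give, with probability bounded below, a path of gain $cQ_m$ (in the original units) in a cylinder of length $3m$ and radius $C\sqrt{mQ_m}$. Concatenate $\lfloor\lambda k/2\rfloor$ translates using (H4).

Fact (C) is Lemma 6 at length $m$, with a union bound over $k^C$ starting cells. Fact (D) is the same argument at length $k_0m$, where $k_0$ is a large constant and $Q_{k_0m}\le Ck_0^{3/4}Q_m$.

Fix a large $L$ and put $R=\{|t|\le L,|y|\le L\}$. The geodesic from 0 to $Ne_1$ *threads* a translate of $R$ if $|F|\le\rho$ on the concentric double $2R$, and the geodesic visits the left face and then the right face within distance 3 of the axis of $R$.

**Lemma 10.** Declare $R$ *exceptional* on some event of probability $o(1)$ determined by the noise in $2R$. For large $k$, large $m$, and $n=\lfloor N/(5L\ell)\rfloor\ge1$, there is a family $\mathcal V$ of translates of $R$ with disjoint doubles, lying between the hyperplanes through $0$ and $Ne_1$, such that
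$$|\mathcal V|\le Cn\,(nQ_N/Q_m)^{(d-1)/2},$$
and the expected number of threaded, non-exceptional members of $\mathcal V$ is at least $cn$. The constants do not depend on $m$ or $N$.

**Proof.** Let $z^i$ be the first point of the geodesic with $t\ge5Li$. Lemma 6 at length $5L\ell$, together with Lemma 9, gives $\mathbb E\sum_i|y(z^i)-y(z^{i-1})|=o(1)\,n$.

In column $i$, that is $5L(i-1)\le t\le5Li$, centre translates of $R$ on the middle hyperplane at the points of $\zeta+5L\mathbb Z^{d-1}$. Call a unit transversal cell of column $i$ bad if, within transversal distance $10L$ of it, one of these translates is exceptional or $|F|>\rho$ for some pair in columns $i-1,i,i+1$.

A cell is bad with probability $o(1)$, and these events have bounded range of dependence in $i$. There are at most $C^n$ sequences of cells with total displacement $O(n)$. A union bound shows that, in mean, only $o(1)\,n$ of the points $z^{i-1}$ lie in bad cells.

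Suppose the cell of $z^{i-1}$ is good and $|y(z^i)-y(z^{i-1})|\le1$. By (5), the geodesic threads any translate in column $i$ whose axis is within 1 of $z^{i-1}$. For an independent uniform $\zeta$, there is such a translate with probability $c(L)>0$. By (7), discarding translates at Euclidean distance more than $C\sqrt{NQ_N}$ from the axis loses at most half the count. Now fix a suitable $\zeta$. ∎

**Proposition 11.** If $d=2$, then for all large records $m$ and all $N\ge Cm$,
$$\sigma_N^2\,Q_N^{1/2}\ge c\,(N/m)^{1/2}Q_m^{5/2}.$$

**Proof.** For $v\in\mathcal V$, let $\mathcal D_v$ be the event (B) with $\lambda=1$ at the centre of $v$, and let $p,p'$ be the two axis points. Let $\pi_v$ be the probability that $v$ is threaded. In the original units, put
$$T^v=\min\big(T_N,\ T(0,p)+|p-p'|-2gE+T(p',Ne_1)\big).$$
This is increasing in $T$, and equals $T_N$ on $\mathcal D_v$. If $v$ is threaded and $L$ is large, (8) gives $T^v\le T_N-gE$. By (H4),
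$$\mathbb E[T_N\mid\mathcal D_v]\le\mathbb ET^v\le\mathbb ET_N-gE\pi_v .$$
Fix $k$. The events $\mathcal D_v$ are independent and their probabilities are bounded below. Bessel's inequality gives $\sigma_N^2\ge cE^2\sum\pi_v^2\ge cE^2n^2/|\mathcal V|$. Insert the bound on $|\mathcal V|$. ∎

## 6. Growth above a record in every dimension

**Proposition 12.** For the shortcut metric, all large records $m$ and all $N\ge Cm$,
$$\sigma_N^2\ge c\,(N/m)^{a_0}Q_m^2 .$$

It is essential that $a_0$ does not depend on $\alpha$. We construct regions, called gates, that act exactly as single edges with uniform weights on the scale $Q_m$.

### 6.1 Gates

Put $r=1+2C_0/c_0$. On the event (C) with $\lambda=1$, a path of nonnegative gain in the slab stays within transversal distance $r-1$ of its starting point.

Let $p(s)$ be the probability that $\{0\le t\le1,|y|\le r\}$ contains a path of gain at least $s$. By (B) and (D), $-k^{-1}\log p(s)\in[c,C']$ for $s\in[g,2g]$. Divide $[g,2g]$ into $J$ intervals of length $\varepsilon$, where $(3/2)^J>C'/c$. For one of these intervals, $[G-\varepsilon,G]$, we have $p(G-\varepsilon)\le p(G)^{2/3}$. Hence
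$$p(G-\varepsilon)^2=o(p(G)).\tag{9}$$

Put $\lambda=\varepsilon/(2C_0)$, $\delta=g\lambda$ and $C_1=4C_0+1$. Put $A_0=1$ and $A_{j+1}=3(64A_j+8C_1+24)$. We then choose $\Lambda$ large, and then $L$ large. Define
$$\Sigma_i=\{i\Lambda\le t\le i\Lambda+1\}\cap2R\quad(i=\pm1,\pm2),\qquad\Sigma_0=\{0\le t\le\lambda\}\cap2R.$$
The *zones* are the sets $\Sigma_i\cap\{|y|\le r\}$, and the *core* is the zone with $i=0$. All five lie in the tube $Z=\{|t|\le3\Lambda,|y|\le r\}$. A shortcut belongs to a set if it is contained in it.

In §§6.1–6.2 all paths lie in $2R$. Let $h_i$ be the largest gain of a path in $\Sigma_i$, and let $T^\circ$ be the passage time without the shortcuts of the core. A state of the core is

- *allowed* if $h_0\le\varepsilon/2$;
- *quiet* if $h_0\le\rho$;
- *fast* if it is allowed, contains the path in (B), and makes all passage times between points of $R$ exceed their distance by at most $\rho$.

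The region $R$ is a **gate** if the following hold. None of them depends on the state of the core.

- **(G1)** $T^\circ(z,z')$ exceeds $|z-z'|$ by at most $\rho$ whenever $z,z'\in R$ and the segment $[z,z']$ stays at $(t,y)$-distance at least $\frac12$ from the core.
- **(G2)** Every path that uses no shortcut of a zone has $S\ge\kappa-\rho$, where $\kappa$ is evaluated at its endpoints.
- **(G3)** For $i\ne0$: paths in $\Sigma_i$ satisfy $S\ge c_0|\Delta y|-C_0$; zone $i$ contains a path of gain at least $G$; and any two paths in $\Sigma_i$ of gain at least $G-\varepsilon$ share a shortcut.
- **(G4)** Given all other shortcuts, the core is quiet with probability at least $\frac12$, and fast with probability at least $\frac12e^{-C'\lambda k}$.

Condition on the event that each of the four outer zones contains a path of gain at least $G$. Then each property holds whp:

- (G1) by (A), (5) and the Harris inequality.
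- (G2) by (A) and independence.
- (G3) because BK and (C) bound its conditional failure probability by $[Cp(G-\varepsilon)^2+Ce^{-2C'k}]/p(G)=o(1)$. Here we covered $\Sigma_i$ by boundedly many cylinders of radius $r$ and used (9).
- (G4) by Markov's inequality. The core is whp quiet by (A). Given also the event (B), it is whp fast by (C), (A) and Harris.

The conditioning event is independent of the shortcuts outside the zones. Call $R$ *exceptional* if, given those shortcuts, it is a gate with probability below $p(G)^4/2$. By Markov's inequality, this has probability $o(1)$.

### 6.2 Properties of a gate

Let $R$ be a gate with an allowed core. Every path $\pi$ contains subpaths $\pi_i\subset\Sigma_i$, possibly empty and in order of increasing $i$, such that
$$S(\pi)\ge\sum_iS(\pi_i)-o(1)\ge-C_1.\tag{10}$$
This is trivial unless $\pi$ ends to the right of its start. In that case the faces of the slabs divide the space between its endpoints into at most 11 strips. Select the first crossing of each strip in $\{t\le0\}$ and the last crossing of each other strip. The remaining pieces have no horizontal displacement, so their reduced cost is nonnegative. The crossings outside the slabs are controlled by (G2).

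With this selection, $\pi$ avoids the core until the end of $\pi_{-1}$ and from the start of $\pi_1$, when these are nonempty.

Call $(u,u')$ *$A$-aligned* if $u$ is on the left face of $R$, $u'$ is on the right face, and $|y(u)|^2,|y(u')|^2\le AL$.

**Lemma 13.** There are shortcut endpoints $p_-,p_+$, not depending on the allowed state of the core, with the following properties.

1. Every optimal path between an $A_2$-aligned pair that meets $Z$ passes through $p_-$ and then $p_+$. It uses the core only between them, and between them it stays inside $R$.
2. Let $w$ be the optimal cost from $p_-$ to $p_+$. The conditional law of the core has a component of mass $c(k)>0$ under which the core is allowed and $w-w_1$ is uniform on $[0,\delta]$. The number $w_1$ does not depend on the core.

**Proof.** Put $\eta=\delta/8$, $h=\sum_{i\ne0}h_i$ and $\kappa_0=(|y(u)|^2+|y(u')|^2)/(2L)$. By (G3), the paths attaining the $h_i$, $i\neq0$, lie within $3r$ of the axis. Join $u$, these four paths and $u'$ using (G1), bypassing the core at $|y|=5r$. By (8), if $\Lambda$ and then $L$ are large, an optimal path $\pi$ satisfies
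$$S(\pi)\le\kappa_0-h+\eta.\tag{11}$$
If the core is fast, we may go through it instead and subtract a further $2\delta$.

Suppose $\pi$ meets $Z$. Apply (G2) before its first visit and after its last visit, and (10) in between. This gives
$$S(\pi)\ge\kappa_0+\sum_iS(\pi_i)-\eta.\tag{12}$$
Since $h_0\le\varepsilon/2$, (11) and (12) show that each $\pi_i$ with $i\ne0$ has gain at least $h_i-\varepsilon\ge G-\varepsilon$. Between visits to $Z$, the path cannot reach $\partial R$: by (G2), (8) and (10), that would give $S(\pi)\ge cL-2C_1$, contrary to (11).

Take two such paths, possibly for different cores. By (G3), their pieces in $\Sigma_{-2}$ share a shortcut, and so do their pieces in $\Sigma_{-1}$. Between these shortcuts both paths are optimal and avoid the core, so they coincide. Let $p_-$ be the first shortcut endpoint with $t\ge-3\Lambda/2$ after $\pi_{-2}$. It is therefore the same for all such paths. Define $p_+$ symmetrically. This proves part 1.

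Now take $u,u'$ on the axis. By (11) and (G2), the optimal path meets $Z$. So its cost is $w$ plus a quantity independent of the core. By (11) and (12), there is $w_1$ such that
$$w<w_1\text{ if fast},\qquad w\ge w_1+\delta\text{ if quiet},\qquad w\ge w_1-1\text{ if allowed}.$$

Let $\psi(s)$ be the conditional probability that the core is allowed and $w\ge s$. We claim that $\psi$ is log-concave. Extend the constant intensity of costs to $+\infty$; the added shortcuts are slower than walking and change nothing. Partition the possible positions in the core into small cells. Move each shortcut to a representative of its cell and keep only the cheapest. The costs are now independent shifted exponentials, and $w$ and $-h_0$ are concave functions of them. Apply Prékopa's theorem and let the mesh tend to zero.

By (G4), $\psi(w_1-1)-\psi(w_1)\ge c(k)$ and $\psi(w_1+\delta)\ge\frac12$. Log-concavity gives $-\psi'\ge c(k)/2$ a.e. on $[w_1,w_1+\delta]$. This proves part 2. ∎

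The next lemma shows that paths crossing the tube at an angle cannot compete.

**Lemma 14.** Let $j\in\{0,1\}$ and let $(u_0,u_0')$ be $A_j$-aligned. Let $\phi$ be a function, and write $\tilde\phi(z)=\phi(z)-z_1$, in units of $E$. Suppose that $\tilde\phi(u_0')-\tilde\phi(u_0)\ge-C_1-1$, and that for all $u\in\partial R$,
$$\tilde\phi(u_0')-\tilde\phi(u)\le\kappa(u,u_0')+1,\qquad\tilde\phi(u)-\tilde\phi(u_0)\le\kappa(u_0,u)+1.\tag{13}$$
Let $\pi$ be a path from $u\in\partial R$ to $u'\in\partial R$ that meets $Z$. If $(u,u')$ is not $A_{j+1}$-aligned, then $\pi$ costs strictly more than $\phi(u')-\phi(u)$.

Condition (13) holds whenever $\phi$ is 1-Lipschitz for $T^\circ$. Indeed, if one of the segments in (13) passes near the core, it can be bent around the core at cost $O(1/L)$, and (G1) applies.

**Proof.** Let $z,z'$ be the first and last points of $\pi$ in $Z$, and put $\mathsf K=\kappa(u,z)+\kappa(z',u')$. By (G2) and (10), $S(\pi)\ge\mathsf K-C_1-1$. We claim that
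$$\kappa(u,u_0')\le\tfrac34\kappa(u,z)+8A_j+1 .$$
If $t(u)\le L/2$, then $L-t(u)\ge1.9\,(t(z)-t(u))$. The claim follows from (8) and $|x+x'|^2\le\frac43|x|^2+4|x'|^2$. If $t(u)>L/2$, then $\kappa(u,z)\ge\ell/E$, while $\kappa(u,u_0')=O(\sqrt{\ell/E})$.

The symmetric bound holds for $\kappa(u_0,u')$. Hence
$$\tilde\phi(u')-\tilde\phi(u)\le\kappa(u,u_0')+\kappa(u_0,u')+C_1+3\le\tfrac34\mathsf K+16A_j+C_1+5.$$
This is less than $S(\pi)$ unless $\mathsf K\le A_{j+1}/3$. In that case (8) shows, for large $L$, that $(u,u')$ is $A_{j+1}$-aligned. ∎

### 6.3 Proof of Proposition 12

Fix $k$ large and take the family $\mathcal V$ of Lemma 10. Since $Q_N\le C(N/m)Q_m$, we have $|\mathcal V|\le n^{d+1}$ for large $n$.

Using extra coins, declare a gate *active* when its core is drawn from the component in Lemma 13. Condition on the set $V$ of active gates and on all shortcuts outside their cores. The active cores $\xi_v$ are then independent, and $x_v=w-w_1$ is uniform on $[0,\delta]$.

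An *excursion* of a path in a region is a maximal subpath inside it. The *list* of a path records, in order, the active gates in which it has an $A_1$-aligned excursion passing through $p_-$ and then $p_+$. The routes are the possible lists, and $\Gamma$ is the list of the geodesic from 0 to $Ne_1$. We check the hypotheses of Lemma 4.

**(R1) and (R2).** The geodesic uses a listed core only between $p_-$ and $p_+$. Indeed, a second excursion meeting $Z$ would either revisit $p_-$, by Lemma 13, or contradict Lemma 14 with $\phi=T(0,\cdot)$.

Fix a list $\gamma$ and the cores off it, and suppose that $\Gamma=\gamma$ is not null. Let $\omega(x)$ be the network in which the listed cores are deleted and each listed gate has a link from $p_-$ to $p_+$ of cost $w_1+x_v$. Let $\hat\gamma$ take these links in order, joined by optimal paths that use no link and no listed core.

Let $P_\gamma$ be the set of $x\in[0,\delta]^{|\gamma|}$ for which $\hat\gamma$ is a geodesic in $\omega(x)$. As in §3, this is an interval polytope. For $x=x_\gamma$, each link is realised by a true path inside its region. So the endpoints of the excursions of $\hat\gamma$ do not depend on the listed cores, and its list is always $\gamma$.

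Let $x'\in P_\gamma$ with $x'\le x_\gamma$, and let $\phi$ be the distance from 0 in $\omega(x')$. We claim that
$$T(z,z')\ge\phi(z')-\phi(z)\tag{14}$$
whenever $z,z'$ lie outside the listed regions or on their boundaries.

Follow a true geodesic from $z$ to $z'$. Only its excursions that use a listed core need attention. If such an excursion is $A_2$-aligned, Lemma 13 turns it into a path in $\omega(x')$ of no greater cost. Otherwise apply Lemma 14 with $j=1$, taking $(u_0,u_0')$ from the excursion of $\hat\gamma$. Its first hypothesis follows from (10), since $x_v-x'_v\le\delta\le1$. This proves (14).

Take $x'=x_\gamma$ in (14). Then $x_\gamma\in P_\gamma$ implies that $\hat\gamma$ is the true geodesic. The converse is clear, so (R1) holds.

Next suppose $x_\gamma\in P_\gamma^\tau$. Take $x'=x_\gamma1_{[1,\tau]}$ and then $x'=x_\gamma1_{[\tau,|\gamma|]}$. By (14), $\hat\gamma$ is a true geodesic up to the end of its $\tau$-th listed excursion, and also from the start of that excursion. So it is the concatenation of the unique geodesics from 0 to $p_+$ and from $p_+$ to $Ne_1$, where $p_+$ belongs to that gate. The gate therefore determines $\gamma$, and (R2) holds.

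**(R3).** Suppose $v\in\mathcal V$ is threaded, at points $u_0,u_0'$, and is not exceptional. Resample its five zones and its coin. With conditional probability at least $c>0$, it becomes an active gate with $x_v\ge\delta/2$.

In that event, (11) gives a path from $u_0$ to $u_0'$ with $S\le-g$, while the old geodesic had $S\ge-\rho$ there. So the passage time from 0 to $Ne_1$ strictly decreases.

Apply Lemma 14 with $j=0$ and with $\phi$ the old distance from 0. If the new geodesic had no $A_1$-aligned excursion meeting $Z$, its cost would be at least $\phi(Ne_1)$, which is impossible. By Lemma 13, $v$ is listed.

Resampling preserves the law of the environment. So Lemma 10 gives
$$\mathbb E\#\{v\in\Gamma:x_v\ge\delta/2\}\ge cn .$$
By (H1), $|\Gamma|\le Cn$. Thus (R3) holds with $D=d+1$, and with $\beta$ independent of $m$ and $N$. Lemma 4 gives $\sigma_N^2\ge cn^{a_0}E^2$. ∎

## 7. Proof of Theorem 1

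For the shortcut metric take $\alpha=\min(a_0/4,1/6)$. In case 2, first take any $\alpha<1/5$ with $\limsup\sigma_n/n^\alpha=\infty$. If the records were bounded, we would have $\sigma_n\le CQ_n\le Cn^\alpha$. This contradicts (4) in case 1, and the choice of $\alpha$ in case 2. So §§5–6 apply.

Since $\sigma_N\le CQ_N$, Propositions 12 and 11 give
$$Q_N\ge c(N/m)^{\chi}Q_m\qquad\text{for large records }m\text{ and }N\ge Cm.\tag{15}$$
Here $\chi=a_0/2$ in case 1 and $\chi=1/5$ in case 2. In both cases $\chi>\alpha$.

If $m$ is the largest record not exceeding $N$, then $Q_N=(N/m)^\alpha Q_m$. By (15), $N/m$ is bounded. Consequently, for every large $N$ there is a record $m$ with $C\le N/m\le C''$. For this $m$ we have $Q_m\ge cQ_N$, and the two propositions give $\sigma_N\ge cQ_N$. Therefore
$$cQ_n\le\sigma_n\le CQ_n\qquad\text{for all }n\ge n_0 .$$
All the assertions now follow from (6), (7), the bound $\mathbb EF_n\le CQ_n$, and $Q_n\ge(n/m)^\alpha Q_m$.

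Finally, let $d=2$. By (4), the shortcut metric also falls under case 2. There (15) gives $\sigma_n\ge cn^{1/5}$, so the argument can be repeated with any $\alpha<1/5$. ∎
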